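\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Frac}{Frac}
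\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Br}{Br}

\title[The Gelfand-Kirillov conjecture]{The base affine space and the Gelfand-Kirillov conjecture for semisimple Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a semisimple Lie algebra satisfies the Gelfand-Kirillov conjecture only if all of its simple factors have type $A$. This settles types $C_n$ and $G_2$, the cases left open by Premet. We also disprove the stable, Poisson, and quantum forms of the conjecture in every type other than $A$. The obstruction is a quaternion algebra on a coadjoint orbit which cannot ramify where the Poisson bracket is regular. As an application, the description of $D(SL_n/U)$ and its Gelfand-Graev action by a Coulomb branch of cotangent type has no analogue for other simple groups.
\end{abstract}

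\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a split semisimple group over a field $k$ of characteristic zero, with Lie algebra $\fg$, maximal unipotent subgroup $U$, Cartan torus $T$, and Weyl group $W$. The enveloping algebra $\cU(\fg)$ is obtained from the algebra $D(G/U)$ of differential operators on the base affine space in two steps: one takes invariants under $T$, and then under the Gelfand-Graev action of $W$ \cite{BBP02,GR15}. Call a skew field a \emph{Weyl field} if it is isomorphic over $k$ to $\Frac(C\otimes D(\A^n))$ for some $n$ and some field $C\supseteq k$. Since $G/U$ is rational, $\Frac D(G/U)$ is a Weyl field, and Gelfand-Kirillov showed that this property survives the first step \cite{GK69}. The conjecture they made in 1966 \cite{GK66} says that it also survives the second. Our main result determines when it does.

\begin{Theorem}\label{thm:main}
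The skew field $\Frac\cU(\fg)$ is a Weyl field if and only if every simple factor of $\fg$ has type $A$. If some factor has another type, then $\Frac(\cU(\fg)\otimes D(\A^m))$ is not a Weyl field for any $m\geq 0$.
\end{Theorem}

The positive statement in type $A$ is due to Gelfand-Kirillov \cite{GK66}. Their conjecture concerned all algebraic Lie algebras, and the first counterexamples, which are not semisimple, were found by Alev-Ooms-Van den Bergh \cite{AOV96}. Premet then disproved it in types $B_n$ ($n\geq3$), $D_n$ ($n\geq 4$), $E_6$, $E_7$, $E_8$, and $F_4$ \cite{Pre10}. To our knowledge the types $C_n$ ($n\geq2$) and $G_2$ have remained open since, and these are the main new cases of Theorem \ref{thm:main}. Our proof treats all types together and does not use Premet's theorem.

Premet reduces modulo $p$ and appeals to the theorem of Colliot-Th\'el\`ene-Kunyavski\u{\i}-Popov-Reichstein that, in the types he considers, $k(\fg^*)$ is not purely transcendental over $k(\fg^*)^G$ \cite{CKPR11}. In types $C_n$ and $G_2$ this extension \emph{is} purely transcendental \cite{CKPR11,AFR13}, so a different obstruction is needed. We find that no choice of coordinates is compatible with the Poisson bracket, even in a weak sense.

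\begin{Theorem}\label{thm:poisson}
Suppose $\fg$ has a simple factor not of type $A$, and let $C=k(\fg^*)^G$. Then $k(\fg^*)$ is not of the form $C(y_1,\dotsc,y_n)$, with the $y_i$ algebraically independent over $C$ and $\{y_i,y_j\}\in C[y_1,\dotsc,y_n]$ for all $i,j$. In particular, the generic coadjoint orbit has no rational Darboux coordinates.
\end{Theorem}

The same obstruction applies to quantum groups. The quantum Gelfand-Kirillov conjecture \cite[Ch. II.10]{BG02} predicts that these have the same skew fields of fractions as quantum affine spaces. It was proved for $\mathfrak{sl}_n$ by Fauquant-Millet \cite{FM99} and for $\mathfrak{gl}_n$ by Futorny-Hartwig \cite{FH14}. Write $\cU_q(\fg)$ for the simply connected quantum group over $\C(q)$, whose Cartan part is indexed by the weight lattice.

\begin{Theorem}\label{thm:quantum}
Let $\fg$ be simple and not of type $A$. Then $\Frac\cU_q(\fg)$ is not isomorphic over $\C(q)$ to the skew field of fractions of
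\[
\C(q)\langle x_1,\dotsc,x_N\rangle/(x_ix_j-q^{m_{ij}}x_jx_i)
\]
for any antisymmetric integer matrix $(m_{ij})$.
\end{Theorem}

Part of our motivation comes from gauge theory. Gannon-Williams identified $D(SL_n/U)$ with a quantized Coulomb branch in the sense of Braverman-Finkelberg-Nakajima \cite{BFN18}, in such a way that the Gelfand-Graev action permutes vertices of a quiver \cite{GWi23}. Gannon-Webster extended the classical limit of this description to parabolic base affine spaces \cite{GWe25}. It is natural to ask whether other groups admit such a description. Given connected complex reductive groups $\mathbf G\trianglelefteq\wt{\mathbf G}$ and a representation $\mathbf N$ of $\wt{\mathbf G}$, let $\cA(\mathbf G,\wt{\mathbf G},\mathbf N)$ be the quantized Coulomb branch algebra at $\hbar=1$, with gauge group $\mathbf G$, matter $T^*\mathbf N$, and flavor group $\wt{\mathbf G}/\mathbf G$.

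\begin{Corollary}\label{cor:coulomb}
Let $k=\C$ and suppose $\fg$ has a simple factor not of type $A$. Then $\cU(\fg)$ is not isomorphic to any of the algebras $\cA(\mathbf G,\wt{\mathbf G},\mathbf N)$, even after passing to skew fields of fractions.
\end{Corollary}

In \cite{GWi23} the algebra $D(G/U)$ arises by gauging a maximal torus of the flavor group, and $W$ acts as the Weyl group of the flavor group. Taking invariants under $T$ and $W$ then identifies $\cU(\fg)$ with an algebra $\cA(\mathbf G,\wt{\mathbf G},\mathbf N)$. Thus, with connected groups and matter of cotangent type, such a description is possible only in type $A$.

The three theorems rest on one geometric statement, Proposition \ref{prop:obstruction}. Over a suitable extension of the field of invariants, the generic orbit carries a nonconstant quaternion algebra. We show that this algebra is unramified along every divisor, on every birational model, at which the bracket is regular. On an affine space with a polynomial bracket it would therefore be constant. The use of unramified Brauer classes goes back to Artin-Mumford \cite{AM72}; the new point is the constraint that the bracket places on ramification.

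To pass from skew fields to brackets we specialize, modulo $p$ for $\cU(\fg)$ and at a root of unity for $\cU_q(\fg)$. Isomorphisms of skew fields were reduced modulo $p$ in \cite{Pre10,Tik22}. Following the work of Tsuchimoto \cite{Tsu05} and Belov-Kanel-Kontsevich \cite{BK07} on the Weyl algebra, we also keep track of the bracket on the center, and use a bound on degrees to return to characteristic zero. The descriptions of the centers that we need are due to Veldkamp \cite{Vel72}, Kac-Radul \cite{KR00}, and De Concini-Kac-Procesi \cite{DKP92}.

\section{Generalities and conventions}

\subsection{Root data}\label{sec:roots}
We take $G$ to be adjoint, and write $B=TU$ for its Borel subgroup and $\fb=\ft\oplus\fu$ for the Lie algebra of $B$. We identify $\fg^*$ with $\fg$ by a nondegenerate invariant form $(\,,)$ defined over $\Q$, and choose root vectors with $(e_\alpha,e_{-\alpha})=1$.

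From now on $\fg$ has a simple factor not of type $A$. Its Dynkin diagram then has a subdiagram of type $B_2$, $G_2$, or $D_4$. We fix one and let $L$ be the corresponding standard Levi subgroup. The longest element $w$ of the Weyl group of $L$ acts by $-1$ on the roots of $L$. We let $\dot w\in L(\Q)$ be its Tits lift, so that $\dot w^2$ is central in $L$.

Exactly one simple root $\gamma$ of $L$ has coefficient $2$ in the highest root of $L$. Let $\varpi$ be the fundamental coweight of $G$ dual to $\gamma$. Let $\beta_1,\dotsc,\beta_j$ be the other simple roots of $L$ together with its highest root. In each of the three types the $\beta_i$ are pairwise strongly orthogonal, and $w=s_{\beta_1}\cdots s_{\beta_j}$. We write $H\subseteq L$ for the image of the product of the corresponding copies of $SL_2$. Each $\langle\beta_i,\varpi\rangle$ is even, so $H$ commutes with $\varpi(-1)$.

\subsection{Twisted orbits}\label{sec:orbits}
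Let $K$ be a field of characteristic zero and $\ve\in K$ a nonsquare. For a $K$-algebra $F$ we write $F'=F[\sqrt\ve]$, and $\sigma$ for its conjugation. Let $\sO$ be the $K$-form of $G/T$ on which conjugation acts by $gT\mapsto\sigma(g)\dot wT$. If $F'$ is a local ring, then a point $x\in\sO(F)$ has a representative $g\in G(F')$, and
\begin{equation}\label{eq:cocycle}
\sigma(g)=g\,t\,\dot w\quad\text{for some }t\in T(F').
\end{equation}
Applying $\sigma$ again gives $t\cdot w(\sigma t)\cdot\dot w^2=1$, hence $\gamma(t)\in F^\times$. Replacing $g$ by another representative multiplies $\gamma(t)$ by a norm from $F'$. We write
\[
a(x)=\gamma(t)\in F^\times/\{\text{norms}\}.
\]
When $F$ is a field this is the same datum as the quaternion algebra $(\ve,a(x))$.

For $h\in H(K')$ with $hT\in\sO(K)$ we define a point $x_h\in\sO(K(s))$ as follows. Put $r=\sqrt s$ and $g=\varpi(r)h\varpi(r)^{-1}$. Since $h$ commutes with $\varpi(-1)$, we have $g\in G(K'(s))$. If $\sigma(h)=ht\dot w$, then $\sigma(g)=g\cdot\varpi(r)\,t\,(w\varpi)(r)^{-1}\cdot\dot w$. Thus $x_h=gT$ is a $K(s)$-point of $\sO$, and
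\begin{equation}\label{eq:curve}
a(x_h)=a(hT)\cdot s.
\end{equation}
Such $h$ exist: in each copy of $SL_2$, take a matrix whose columns are eigenvectors of $\left(\begin{smallmatrix}0&\ve\\1&0\end{smallmatrix}\right)$.

\subsection{Brackets}\label{sec:brackets}
A \emph{bracket} on a field $F\supseteq K$ is an alternating $K$-linear biderivation. It extends uniquely to any finite extension of $F$, and it defines an alternating $F$-bilinear form $\Pi$ on $\Omega_{F/K}$ with $\Pi(df,df')=\{f,f'\}$.

Write $\partial_\alpha$ and $\delta_\alpha$ for the vector fields on $G$ which differentiate along $g\exp(ze_\alpha)$ and $\exp(ze_\alpha)g$, respectively. An \emph{orbit bracket} is a bracket on $K(\sO)$ whose extension to $K'(G/T)$ is given by a bivector
\begin{equation}\label{eq:bivector}
\sum_{\alpha>0}c_\alpha\,\partial_\alpha\wedge\partial_{-\alpha}+c_0\sum_{\alpha>0}\delta_\alpha\wedge\delta_{-\alpha},\qquad c_\alpha,c_0\in K'.
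\end{equation}
We set $c_{-\alpha}=-c_\alpha$ and require the $c_\alpha$, as $\alpha$ runs over all roots, to be pairwise distinct.

There are two examples. First, suppose $\mu\in\ft(K')$ satisfies $\sigma\mu=w\mu$ and that the roots take distinct values at $\mu$. Then $gT\mapsto\Ad(g)\mu$ identifies $\sO$ with the coadjoint orbit $\sO_\mu$ through $\mu$. The Kirillov-Kostant bracket is an orbit bracket, with $c_\alpha=1/\alpha(\mu)$ and $c_0=0$.

Second, let $\wt G\supseteq\wt T$ be the simply connected cover of $G\supseteq T$. Suppose $t\in\wt T(K')$ satisfies $\sigma t=wt$ and that the roots take distinct values at $t$. Then $\sO$ is the conjugacy class of $t$. The Semenov-Tian-Shansky bracket on $\wt G$ \cite{STS85} is the sum of a conjugation-invariant bivector and the bivector by which the standard $r$-matrix acts through conjugation \cite{AKM02}. Up to a scalar, its restriction to $\sO$ is (\ref{eq:bivector}) with $c_\alpha=(\alpha(t)+1)/(\alpha(t)-1)$ and $c_0=\pm1$. So it too is an orbit bracket.

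\subsection{Specialization}\label{sec:specialization}
In this subsection $k$ is a field with an infinite family of discrete valuations $v$, such that each nonzero element of $k$ is a unit for almost all (i.e. all but finitely many) $v$. We write $o_v$ for the valuation ring and $\pi_v$ for a uniformizer.

Let $\cA$ be a Noetherian domain over $k$, with a basis consisting of monomials in a fixed finite subset of that basis. We call $\cA$ \emph{specializable} if, for almost all $v$, the $o_v$-span of the basis is a subring whose reduction $\cA_v$ is a domain, finite over a finitely generated central subalgebra. The minimum of $v$ on coefficients is then a valuation $v_\cA$ on $\cA$. It extends uniquely to $\Frac\cA$ \cite[Ch. 9]{Coh95}, with residue skew field $\Frac\cA_v$. A given nonzero element of $\Frac\cA$ has valuation zero for almost all $v$.

The center of $\Frac\cA_v$ is the fraction field of the center of $\cA_v$. It carries Hayashi's bracket \cite{Hay88}: if $z,z'$ are lifts of two central elements to the valuation ring, their bracket is the residue of $[z,z']/\pi_v$. This depends only on the valued skew field and on $\pi_v$.

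\begin{Lemma}\label{lem:specialize}
Let $\cA$ and $\cB$ be specializable $k$-algebras with $\Frac\cA=\Frac\cB$. Then $v_\cA=v_\cB$ for almost all $v$. In particular $\Frac\cA_v=\Frac\cB_v$, and the two brackets on its center agree.
\end{Lemma}

\begin{proof}
Write each of the finitely many generators of $\cA$ as $b_1b_2^{-1}$ with $b_1,b_2\in\cB$. For almost all $v$, the generators of $\cB$ and the elements $b_2$ have $v_\cA=0$, and the $b_1,b_2$ have coefficients in $o_v$. We then obtain a homomorphism $\cB_v\to\Frac\cA_v$ whose image generates $\Frac\cA_v$ as a skew field.

Let $Z\subseteq\cB_v$ be a finitely generated central subalgebra over which $\cB_v$ is finite, and let $\bar Z$ be its image. The image of $\cB_v$ is a domain finite over $\bar Z$, so inverting $\bar Z\setminus0$ gives a skew field, which must be $\Frac\cA_v$. Hence the center of $\Frac\cA_v$ has transcendence degree $\dim\bar Z\leq\dim Z$. The same argument with $\cA$ and $\cB$ exchanged gives the opposite inequality. So $Z\to\bar Z$ is injective. Every nonzero ideal of $\cB_v$ meets $Z$, hence $\cB_v\to\Frac\cA_v$ is injective. This says that $v_\cA$ and $v_\cB$ agree on $\cB$, and therefore on $\Frac\cB$.
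\end{proof}

\section{Brackets and ramification}\label{sec:ramification}

We keep the notation of Sections \ref{sec:roots} to \ref{sec:brackets}. This section proves the following obstruction to the existence of polynomial coordinates.

\begin{Proposition}\label{prop:obstruction}
Let $X$ be a smooth irreducible $K$-variety with a dominant morphism to $\sO$, and let $K(X)$ carry a bracket which restricts to an orbit bracket on $K(\sO)$. Suppose that one of the points $x_h\in\sO(K(s))$ lifts to $X(K(s))$. Then $K(X)$ is not the fraction field of a polynomial algebra $K[y_1,\dotsc,y_n]$ which is closed under the bracket.
\end{Proposition}

The lifting hypothesis always holds for $X=\sO\times\A^{2m}$. By (\ref{eq:curve}) it ensures that $a(x)$ is not constant. The substance of the proposition lies in the following lemma.

\begin{Lemma}\label{lem:unramified}
Let $F\supseteq K(\sO)$ be a field with a bracket extending an orbit bracket, and let $x\in\sO(F)$ be the generic point. Let $O\supseteq K$ be a discrete valuation ring with fraction field $F$. Suppose that $\{O,O\}\subseteq O$ and that $\ve$ is not a square in the residue field $F_0$ of $O$. Then $a(x)$ has even valuation.
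\end{Lemma}

Norms from $F'$ have even valuation, so the statement makes sense. Before giving the proof we describe its idea. After adjoining a square root $r$ of a uniformizer, an element of $B$ moves $x$ to an integral point. If $a(x)$ has odd valuation, then $r\mapsto-r$ acts at this point by a nontrivial involution. We find two $1$-forms which are odd for this involution and whose bracket is a unit. We then show that both can be made divisible by $r$, which is incompatible with $\{O,O\}\subseteq O$.

\begin{proof}[Proof of Lemma \ref{lem:unramified}]
\emph{Step 1: reduction to the Levi.} Let $U_P$ and $U_P^-$ be the unipotent radicals of the two opposite parabolics with Levi $L$. The projection $U_P^-LU_P\to L\to L/Z(L)$ commutes with left and right translation by $L$. It therefore induces a dominant rational map from $\sO$ to the twisted orbit of $L/Z(L)$. This map is defined over $K$ and preserves (\ref{eq:cocycle}), hence also $a(x)$. If $\alpha$ is a root of $U_P$, then functions pulled back along it are killed by $\partial_\alpha$ and by $\delta_{-\alpha}$. Only the roots of $L$ then contribute to (\ref{eq:bivector}), so these functions form a subfield with an orbit bracket. We may thus assume that $G=L/Z(L)$, so that $w=-1$.

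\emph{Step 2: moving $x$ to an integral point.} Let $s$ be a uniformizer of $O$, and put $E=F'(r)$ with $r^2=s$. The ring $O_E=O'[r]$ is a discrete valuation ring with residue field $F_0'$. The Galois group $\Gamma$ of $E/F$ is generated by $\sigma$, which fixes $r$, and the involution $\iota:r\mapsto-r$, which fixes $F'$.

Choose $g\in G(F')$ and $t$ as in (\ref{eq:cocycle}). Write $t=\kappa(s)t'$, with $\kappa$ a cocharacter of $T$ and $t'\in T(O')$. The valuation of $a(x)$ is $\langle\gamma,\kappa\rangle$. We suppose that it is odd, so that $\kappa(-1)\neq1$, and derive a contradiction.

The representative $\wt g=g\kappa(r)$ of $x$ satisfies
\[
\sigma(\wt g)=\wt g\,t'\dot w,\qquad\iota(\wt g)=\wt g\,\kappa(-1).
\]
Hence the coset $\wt g\,G(O_E)$ is fixed by $\Gamma$. By the Iwasawa decomposition it equals $u\,\nu(r)G(O_E)$ for some cocharacter $\nu$ and some $u\in U(E)$. The possible $u$ form a $\Gamma$-stable coset of $\nu(r)U(O_E)\nu(r)^{-1}$. The filtration of this group by height is $\Gamma$-stable, and its quotients are $\Q$-vector spaces. So its first cohomology is trivial, and we may take $u\in U(F)$.

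Put $b=u\,\nu(r)$ and $\tau=\nu(-1)$. Then $\wt g=b\,g_1$ with $g_1\in G(O_E)$, and
\begin{equation}\label{eq:galois}
\sigma(g_1)=g_1t'\dot w,\qquad\iota(g_1)=\tau\,g_1\,\kappa(-1).
\end{equation}
Let $g_0\in G(F_0')$ be the reduction of $g_1$. The second equation reduces to $\tau=g_0\kappa(-1)g_0^{-1}$. In particular $\tau\neq1$, and so $\nu\neq0$.

\emph{Step 3: linear algebra over the residue field.} Let $\fs=\Ad(g_1)\ft(O_E)$. Its orthogonal complement $\fs^\perp\subseteq\fg(O_E)$ has the basis $\Ad(g_1)e_\alpha$. Let $J$ be the endomorphism of $\fs^\perp$ which acts on $\Ad(g_1)e_{-\alpha}$ by $c_\alpha$. Write $\fs_0$ and $J_0$ for the reductions of $\fs$ and $J$. In this step all spaces are taken over $F_0'$.

We first claim that
\begin{equation}\label{eq:transverse}
\fs_0\cap\fb=0,\qquad\text{or equivalently}\qquad\fs_0^\perp+\fu=\fg.
\end{equation}
The intersection is $\sigma$-stable, so it suffices to consider a $\sigma$-fixed element $\xi=\Ad(g_0)\xi'$ of it. By (\ref{eq:galois}) we have $\sigma\xi'=-\xi'$. Thus the eigenvalues $\alpha(\xi')$ of $\operatorname{ad}\xi$ lie in $\sqrt\ve\,F_0$. They also lie in $F_0$, because $\xi\in\fb(F_0)$. Hence they vanish, and $\xi=0$.

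Next let $\fm\subseteq\fg$ be the $(-1)$-eigenspace of $\Ad\tau$, and put $\fm^+=\fm\cap\fu$. As $\fm$ is spanned by the $e_\alpha$ with $\langle\alpha,\nu\rangle$ odd, the space $\fm^+$ is nonzero, $\sigma$-stable, and equal to its own orthogonal complement in $\fm$. As $\fm$ is also spanned by the $\Ad(g_0)e_\alpha$ with $\langle\alpha,\kappa\rangle$ odd, it is contained in $\fs_0^\perp$ and stable under $J_0$. We claim that
\begin{equation}\label{eq:nonisotropic}
(J_0\fm^+,\fm^+)\neq0.
\end{equation}
Otherwise $J_0\fm^+\subseteq\fm^+$. The eigenvalues of $J_0$ are distinct, so $\fm^+$ would contain some $\Ad(g_0)e_\alpha$. By (\ref{eq:galois}), $\sigma$ takes this vector to a nonzero multiple of $\Ad(g_0)e_{-\alpha}$. Thus $\fm^+$ would contain both, which is impossible since it is isotropic.

\emph{Step 4: three $1$-forms.} Let $M=\fb(O_E)\cap\fs^\perp$. By (\ref{eq:transverse}) and Nakayama's lemma, $\fs^\perp+\fu(O_E)=\fg(O_E)$. It follows that $M$ surjects onto $\fb(O_E)/\fu(O_E)=\ft(O_E)$, and that the reduction of $M$ is $\fb\cap\fs_0^\perp\supseteq\fm^+$. By (\ref{eq:galois}), $M$ is stable under the involution $\iota'=\Ad(\tau)\circ\iota$.

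Regard $\nu$ as an element of $\ft$. It is nonzero, as the characteristic is zero. Lifting to $M$ and projecting to the eigenspaces of $\iota'$, we obtain from (\ref{eq:nonisotropic}) elements $\eta_0,\eta_1,\eta_2\in M$ such that
\[
\iota'\eta_0=\eta_0,\quad(\nu,\eta_0)=1,\qquad\iota'\eta_1=-\eta_1,\quad\iota'\eta_2=-\eta_2,\quad(J\eta_1,\eta_2)\in O_E^\times.
\]

For $\eta\in M$ define a $1$-form $\vartheta(\eta)\in\Omega_{E/K}$ by
\begin{equation}\label{eq:theta}
\vartheta(\eta)=\bigl(\wt g^{-1}d\wt g,\ \Ad(g_1)^{-1}\eta\bigr)=(\nu,\eta)\,\frac{dr}{r}+(dg_1\,g_1^{-1},\eta).
\end{equation}
The second equality holds because $b^{-1}db\equiv\nu\,dr/r$ modulo $\fu$, and $\eta\in\fb=\fu^\perp$. Since $\eta\in\fs^\perp$, the form $\vartheta(\eta)$ is the pullback of a covector on $G/T$ at $x$. This covector takes the value $(\Ad(g_1)e_\alpha,\eta)$ on $\partial_\alpha$ and the value $(e_\alpha,\Ad(b)\eta)$ on $\delta_\alpha$. The latter is zero for $\alpha>0$, so the second sum in (\ref{eq:bivector}) does not contribute, and
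\begin{equation}\label{eq:pairing}
\Pi(\vartheta(\eta),\vartheta(\eta'))=(J\eta,\eta')\qquad\text{for all }\eta,\eta'\in M.
\end{equation}

Let $\Lambda\subseteq\Omega_{F'/K}$ be the $O'$-span of the forms $df$ with $f\in O'$. The hypothesis on $O$ gives $\Pi(\Lambda,\Lambda)\subseteq O'$. Since $r\,dr=ds/2$, we have
\[
O_E\,dO_E\subseteq\Lambda\oplus r\Bigl(\Lambda+O'\frac{dr}{r}\Bigr),
\]
and $\iota$ acts on the two summands by $1$ and $-1$. The last term of (\ref{eq:theta}) lies in $O_E\,dO_E$, as $g_1$ is integral. By (\ref{eq:galois}), $\iota$ acts on $dg_1\,g_1^{-1}$ by $\Ad\tau$. Therefore each of the two terms of $\vartheta(\eta_i)$ has the same parity under $\iota$ as $\eta_i$ has under $\iota'$. We obtain
\[
\vartheta(\eta_0)\in\frac{dr}{r}+\Lambda,\qquad\vartheta(\eta_i)\in r\Bigl(f_i\frac{dr}{r}+\Lambda\Bigr)\quad(i=1,2)
\]
for some $f_1,f_2\in O'$.

Now put $\eta_i'=\eta_i-rf_i\eta_0$. Then $\vartheta(\eta'_i)\in r\Lambda$, so $\Pi(\vartheta(\eta_1'),\vartheta(\eta_2'))\in sO'$. But $\eta_i'\equiv\eta_i$ modulo $r$, so by (\ref{eq:pairing}) this element is a unit. This is the desired contradiction.
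\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:obstruction}]
Suppose $F=K(X)$ is the fraction field of a polynomial algebra $K[y]$ which is closed under the bracket. Let $a\in F^\times$ represent $a(x)$, where $x\in\sO(F)$ is the generic point. Each localization of $K[y]$ is closed under the bracket. By Lemma \ref{lem:unramified}, any irreducible polynomial which occurs in $a$ with odd multiplicity has $\sqrt\ve$ in its residue field. Such a polynomial splits into two conjugate factors over $K'$, so it is a constant times a norm. Squares are also norms. Hence $a(x)$ is represented by a constant $c\in K^\times$.

Let $z\in X(K(s))$ lift $x_h$, and let $R$ be the local ring of $X$ at the image of $z$. Then $R$ is regular, and $R'$ is local because $\ve$ is not a square in $K(s)$. We may therefore choose $a\in R^\times$, by applying (\ref{eq:cocycle}) over $R$. The class $(\ve,a/c)\in\Br(R)$ vanishes in $\Br(F)$, so it is zero \cite[Thm. 7.2]{AG60}. Evaluating at $z$, we find that $a(x_h)/c$ is a norm from $K'(s)$. But norms have even order at $s=0$, which contradicts (\ref{eq:curve}).
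\end{proof}

We end the section with two informal comments. The centralizer of $x$ in Step 2 is an anisotropic torus. It fixes a vertex of the Bruhat-Tits building, and the proof shows that this vertex must be special. Type $A$ is the only type in which all vertices are special, which explains its role in our results. Also, the choice of $\eta_0$ can fail in characteristic $p$, where $\nu$ may be divisible by $p$. This is why the proof of Theorem \ref{thm:main} has to return to characteristic zero.

\section{Proofs of main results}

We first fix a generic parameter. Given a field $k$ of characteristic different from $2$, let $\lambda_+$ and $\lambda_-$ be independent generic points of the two eigenspaces of $w$ on $\ft$, and let $\ve$ be a further indeterminate. We set
\begin{equation}\label{eq:generic}
K=k(\ve,\lambda_+,\lambda_-),\qquad\lambda=\lambda_++\sqrt\ve\,\lambda_-\in\ft(K').
\end{equation}
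Then $\lambda$ is a generic point of $\ft$, and $\sigma\lambda=w\lambda$. Evaluation at $\lambda$ thus embeds $k(\ft)^W$ in $K$.

\begin{proof}[Proof of Theorem \ref{thm:poisson}]
We have $C=k(\ft)^W$, and $k(\fg^*)$ is the function field of the generic fiber of $\fg^*\to\ft/W$. The base change of this fiber to $K$ is $\sO_\lambda$. Coordinates as in the statement would give $K(\sO_\lambda)=K(y_1,\dotsc,y_n)$ with $K[y_1,\dotsc,y_n]$ closed under the bracket. This contradicts Proposition \ref{prop:obstruction} for $X=\sO_\lambda$.
\end{proof}

For Theorem \ref{thm:main} we recall the structure of the center in characteristic $p$. Fix a Chevalley basis of $\fg$. For $\xi$ in this basis put $z_\xi=\xi^p-\xi$ if $\xi\in\ft$, and $z_\xi=\xi^p$ otherwise, and extend $\xi\mapsto z_\xi$ linearly. Let $\lambda\mapsto\lambda^{(p)}$ be the finite $W$-equivariant self-map of $\ft$ defined by $(\lambda^{(p)},\xi)=(\lambda,\xi)^p-(\lambda,\xi)$ for $\xi$ in the coroot lattice.

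\begin{Theorem}[\cite{Vel72,MR99,KR00}]\label{thm:modularcenter}
Over a field of sufficiently large characteristic $p$, the center of $\cU(\fg)$ is the ring of functions on $\fg^*\times_{\ft/W}\ft/W$. The coordinates on the first factor are the $z_\xi$. The functions on the second factor are generated by reductions of central elements from characteristic zero, and this factor maps to $\ft/W$ by $\lambda\mapsto\lambda^{(p)}$. The bracket of Section \ref{sec:specialization}, for the uniformizer $p$, satisfies $\{z_\xi,z_\eta\}=-z_{[\xi,\eta]}$.
\end{Theorem}

Likewise, the center of the Weyl algebra in characteristic $p$ is the polynomial algebra on the $p$th powers $z_\xi=\xi^p$ of its generators. Its bracket is the negative of the standard one, since $p!/p\equiv-1$ modulo $p$ (see \cite{BK07}).

\begin{proof}[Proof of Theorem \ref{thm:main}]
If all factors have type $A$, the claim follows from \cite{GK66} by taking tensor products. Otherwise put $\cA=\cU(\fg)\otimes D(\A^m)$, and suppose that $\Frac\cA$ is a Weyl field.

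\emph{Step 1: reduction modulo $p$.} Let $Z\cong k[\ft]^W$ be the center of $\cU(\fg)$. Every nonzero ideal of $\cU(\fg)$ meets $Z$ \cite[Sec. 4.2]{Dix96}, and $D(\A^m)$ is central simple. So the center of $\Frac\cA$ is $\Frac Z$. Hence $\Frac\cA=\Frac\cB$, where $\cB=Z\otimes D(\A^n)$ is generated by $Z$ and by Weyl generators $x_1,\dotsc,x_{2n}$.

The $x_i$ are fractions of elements of $\cA$, and the generators of $\cA$ are fractions of elements of $\cB$. Only finitely many scalars occur in these expressions, so we may assume that $k$ is finitely generated over $\Q$. For each large prime $p$, choose a discrete valuation of $k$ with uniformizer $p$, by extending the Gauss valuation from a purely transcendental subfield of finite index. Write $k_p$ for its residue field. With their Poincar\'e-Birkhoff-Witt bases, and with polynomial generators of $Z$ defined over $\Q$, both $\cA$ and $\cB$ are specializable.

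For almost all $p$, Lemma \ref{lem:specialize} identifies the centers of $\Frac\cA_p$ and $\Frac\cB_p$, together with their brackets. The identification is linear over $C_p=k_p(\ft)^W$. Let $K_p\supseteq C_p$ and $\lambda$ be given by (\ref{eq:generic}) for the field $k_p$. Extending scalars to $K_p$ and using Theorem \ref{thm:modularcenter}, we obtain a birational map
\[
\phi_p:\A^{2n}\dashrightarrow\sO_{\lambda^{(p)}}\times\A^{2m}\subseteq\fg^*\times\A^{2m}
\]
over $K_p$ which preserves the standard brackets. Its components express the $z_\xi$, for $\xi$ a generator of $\cA$, as rational functions of $x_1^p,\dotsc,x_{2n}^p$. Note that $\sigma\lambda^{(p)}=w\lambda^{(p)}$. The roots take distinct values at $\lambda^{(p)}$, since it is a generic point of $\ft$.

\emph{Step 2: a bound on degrees.} Choose $N$ such that each generator $\xi$ of $\cA$ can be written as $b_1b_2^{-1}$, where $b_1,b_2\in\cB$ have degree at most $N$ in the $x_i$. For almost all $p$ these elements have nonzero reductions. We claim that $z_\xi$ is then a quotient of two polynomials in the $x_i^p$, over $C_p$, of degree at most $N$.

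The skew field $\Frac\cB_p$ has dimension $p^{2n}$ over its center $C_p(x_1^p,\dotsc,x_{2n}^p)$. Let $\Nm$ denote the determinant of left multiplication. Use the basis of monomials $x^I$ with all exponents less than $p$. The $(I',I)$ entry of the matrix of $b_i$ is a polynomial in $x_1^p,\dotsc,x_{2n}^p$ of degree at most $(N+|I|-|I'|)/p$. Hence $\Nm(b_i)$ is a polynomial of degree at most $p^{2n-1}N$.

On the other hand, $\xi$ is not central, and it is a root of $y^p-y-z_\xi$ or of $y^p-z_\xi$. Its degree over the center divides $p^{2n}$, so this is its minimal polynomial. Therefore
\[
z_\xi^{\,p^{2n-1}}=\Nm(\xi)=\Nm(b_1)/\Nm(b_2).
\]
Writing $z_\xi$ in lowest terms proves the claim.

\emph{Step 3: return to characteristic zero.} Let $K$ now be the ultraproduct of the fields $K_p$ along a nonprincipal ultrafilter. It has characteristic zero, and $\ve$ is not a square in it. The $\lambda^{(p)}$ define $\mu\in\ft(K')$ with $\sigma\mu=w\mu$, at which the roots take distinct values. By Step 2, the $\phi_p$ define a rational map
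\[
\phi:\A^{2n}\dashrightarrow\fg^*\times\A^{2m}
\]
over $K$. That $\phi$ preserves brackets and lands in $\sO_\mu\times\A^{2m}$ is expressed by finitely many polynomial identities in its coefficients and in $\mu$. These hold since they hold for the $\phi_p$.

For rational maps of bounded degree, being generically injective on geometric points is a constructible condition on the coefficients, defined over $\mathbb Z$. This follows from Chevalley's theorem and the constructibility of fiber dimension. The $\phi_p$ satisfy this condition, hence so does $\phi$. Its source and target have the same dimension and the characteristic is zero, so $\phi$ is birational onto $\sO_\mu\times\A^{2m}$. This contradicts Proposition \ref{prop:obstruction} for $X=\sO_\mu\times\A^{2m}$.
\end{proof}

We turn to quantum groups. Let $G^*$ be the Poisson dual group of $\wt G$. As a variety it is $U^-\times\wt T\times U$, and we have the \'etale map
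\[
G^*\to\wt G,\qquad(u_-,t,u_+)\mapsto u_-t^2u_+.
\]
This map is Poisson for the Semenov-Tian-Shansky bracket. The connected components of the preimage of a regular semisimple class are symplectic leaves of $G^*$ \cite{STS85,DKP92}.

\begin{Theorem}[\cite{DK90,DKP92,DP93}]\label{thm:quantumcenter}
For all sufficiently large primes $\ell$, the Poincar\'e-Birkhoff-Witt basis of $\cU_q(\fg)$ defines a specialization at a primitive $\ell$th root of unity. This is a domain, finite over its center. The center is the ring of functions on $G^*\times_{\wt T/W}\wt T/W$, where $G^*$ maps to $\wt T/W$ through the adjoint quotient of $\wt G$, and the second factor maps by $t\mapsto t^\ell$. Up to a nonzero scalar, the bracket of Section \ref{sec:specialization} is that of $G^*$, and functions on the second factor are central for it.
\end{Theorem}

\begin{proof}[Proof of Theorem \ref{thm:quantum}]
Suppose $\Frac\cU_q(\fg)=\Frac\cB$ with $\cB$ a quantum affine space as in the statement. After a monomial change of variables, we may assume that $x_{n+1},\dotsc,x_N$ are central and that $(m_{ij})_{i,j\leq n}$ is nondegenerate. We apply Lemma \ref{lem:specialize} to the valuations of $\C(q)$ at primitive $\ell$th roots of unity, for $\ell$ prime.

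For large $\ell$, the center of the specialization of $\Frac\cB$ is $C(y_1,\dotsc,y_n)$, where $y_i=x_i^\ell$ and $C=\C(x_{n+1},\dotsc,x_N)$. Up to a scalar its bracket is $\{y_i,y_j\}=m_{ij}y_iy_j$, and $C$ is the center of this bracket. By Theorem \ref{thm:quantumcenter} this field is also the function field of the generic fiber $X_0$ of
\[
G^*\times_{\wt T/W}\wt T/W\to\wt T/W.
\]
The variety $X_0$ is smooth and symplectic over $\C(\wt T)^W$. Hence $C$ is a finite extension of $\C(\wt T)^W$, and $X_0$ is a variety over $C$.

We now choose a multiplicative version of (\ref{eq:generic}). Let $t_0$ be a generic point of the connected center of the preimage of $L$ in $\wt G$. Let $\ve,u_1,\dotsc,u_j$ be indeterminates, and set
\[
K=\C(\ve,t_0,u_1,\dotsc,u_j),\qquad t_i=\frac{u_i+\sqrt\ve}{u_i-\sqrt\ve},\qquad t=t_0^2\prod_i\beta_i^\vee(t_i).
\]
Then $t$ is a generic point of $\wt T$ with $\sigma t=wt$, so it embeds $\C(\wt T)^W$ in $K$. The base change $X_1$ of $X_0$ to $K$ is the preimage in $G^*$ of the conjugacy class $\sO$ of $t^\ell$. By Section \ref{sec:brackets}, the bracket on each component of $X_1$ extends an orbit bracket.

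Let $\varphi_i:SL_2\to\wt G$ be the homomorphism attached to $\beta_i$. Put $\theta_i=t_i^\ell+t_i^{-\ell}-2\in K$, and consider
\[
t_0^{2\ell}\prod_i\varphi_i\left(\begin{pmatrix}1&0\\1&1\end{pmatrix}\begin{pmatrix}1&\theta_i\\0&1\end{pmatrix}\right)\in\wt G(K).
\]
The $i$th matrix has eigenvalues $t_i^{\pm\ell}$. So this element is a point $hT\in\sO(K)$ with $h\in H(K')$. The point $x_h$ is its conjugate by $\varpi(\sqrt s)$, and this lies in $U^-\,t_0^{2\ell}\,U$. As $t_0^{2\ell}$ is a square in $\wt T(K)$, the point $x_h$ lifts to $X_1(K(s))$.

Let $X$ be the component of $X_1$ containing this lift. Since $K$ is algebraically closed in $K(s)$, the lift determines an embedding $C\to K$, and $X=X_0\times_CK$. Thus $K(X)=K(y_1,\dotsc,y_n)$ with $K[y_1,\dotsc,y_n]$ closed under the bracket. This contradicts Proposition \ref{prop:obstruction}.
\end{proof}

Finally we deduce the statement about Coulomb branches. The argument follows the pattern of the proof of the Gelfand-Kirillov conjecture for $W$-algebras of type $A$ in \cite{FMO10}.

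\begin{proof}[Proof of Corollary \ref{cor:coulomb}]
By Theorem \ref{thm:main} it suffices to show that $\Frac\cA(\mathbf G,\wt{\mathbf G},\mathbf N)$ is always a Weyl field. Let $\mathbf T$ and $\mathbf W$ be a maximal torus and the Weyl group of $\mathbf G$. Let $\mathfrak f$ and $\mathbf W_F$ be a Cartan subalgebra and the Weyl group of the flavor group. Localization to torus fixed points \cite[Sec. 5]{BFN18} gives
\[
\Frac\cA(\mathbf G,\wt{\mathbf G},\mathbf N)\cong\Frac\bigl(D(\mathbf T^\vee)\otimes\C[\mathfrak f]\bigr)^{\mathbf W\times\mathbf W_F},
\]
where each Weyl group acts on its own tensor factor. The skew field $(\Frac D(\mathbf T^\vee))^{\mathbf W}$ is the skew field of fractions of the differential operators on $\C(\mathbf T^\vee)^{\mathbf W}$ \cite{FS20}. This last field is purely transcendental over $\C$, because the multiplicative invariants of a reflection group form an affine monoid algebra \cite[Ch. 6]{Lor05}. So the right-hand side is a Weyl field with center $\C(\mathfrak f)^{\mathbf W_F}$.
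\end{proof}

We finish with two comments on the scope of these results.

\begin{Remark}
Gannon-Williams suggest that their theorems should extend to orthogonal and symplectic groups by way of orthosymplectic quivers \cite[Sec. 1]{GWi23}. Corollary \ref{cor:coulomb} does not conflict with this, since the matter in those theories is not of cotangent type. It shows that this feature cannot be avoided by choosing a different theory with connected gauge and flavor groups.
\end{Remark}

\begin{Remark}
Theorem \ref{thm:quantum} concerns the simply connected form of the quantum group at a transcendental parameter. We have not treated the other forms, or algebraic values of $q$.
\end{Remark}

\end{document}
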